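\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sym}{\odot^2_\circ\mathbb{R}^3}

\title[A non-abelian HK/QK correspondence]{A non-abelian hyper-K\"ahler/quaternion-K\"ahler correspondence and Einstein metrics \\ on monopole moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish an explicit correspondence between hyper-K\"ahler manifolds with an $SU(2)$ action permuting the complex structures and quaternion-K\"ahler manifolds of the same dimension with $SU(2)$ symmetry. Every such hyper-K\"ahler metric lies in a canonical one-parameter family of invariant quaternion-K\"ahler metrics. If it is complete, so are the members of negative scalar curvature. Conversely, every $SU(2)$-invariant quaternion-K\"ahler metric satisfying an open condition arises in this way, from a unique hyper-K\"ahler metric.

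As an application, the moduli space of centred Euclidean monopoles of any charge $k\ge2$ carries complete rotationally invariant quaternion-K\"ahler metrics which converge to its $L^2$ metric. In charge two, the positively curved half of the family contains Hitchin's anti-self-dual Einstein orbifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This article constructs quaternion-K\"ahler metrics from hyper-K\"ahler metrics with a rotational $SU(2)$ symmetry, and shows that the construction can be reversed. In four dimensions the metrics are anti-self-dual (ASD) and Einstein. Our starting point is Moy's study \cite{M26} of the obstructions to such metrics, which closes by pointing to moduli spaces of monopoles. We approach those spaces from the side of existence.

\subsection*{Anti-self-dual Einstein metrics with symmetry}
An ASD Einstein metric with a Killing vector is governed by the same Toda equation as a hyper-K\"ahler metric with a Killing vector rotating the complex structures. This is the four-dimensional case of the \emph{hyper-K\"ahler/quaternion-K\"ahler correspondence} of Haydys \cite{Ha08}; see also \cite{APP11,ACM13}. That correspondence depends on the choice of a circle, and in general it retains only the symmetries commuting with the circle.

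For $SU(2)$ symmetry, the four-dimensional equations lead to Painlev\'e VI and were solved by Tod \cite{T94} and Hitchin \cite{H95}. Among the solutions is Hitchin's sequence of orbifold metrics on $S^4$ \cite{H96}. They were found as metrics on spaces of centred hyperbolic $2$-monopoles, and they converge to the Atiyah--Hitchin metric \cite{AH88}. Hitchin later extended his twistor construction to some monopoles with larger gauge group \cite{H08}, but higher charge has remained out of reach; see \cite{BS13,FH24}. One would like to know whether the monopole metric of every charge has a rotationally invariant quaternion-K\"ahler deformation, and whether Hitchin's metrics are an instance of a general mechanism. We answer both questions affirmatively.

\subsection*{The correspondence}
A permuting action on a hyper-K\"ahler manifold $Y$ determines primitives $\theta_a$ of the K\"ahler forms, a function $f$, and a trace-free symmetric $3\times3$ matrix of functions $\rho$ (\S\ref{calculus}). In \S\ref{reduction} we prove that
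\[
\{\rho=0,\ f<0\}/SU(2)
\]
is a quaternion-K\"ahler orbifold of dimension $\dim Y-8$, and that it is complete if $Y$ is.

We then apply this reduction to the product of $Y$ with an eight-dimensional space of solutions to Nahm's equations (\S\ref{nahm}). The outcome is a family of connection forms
\begin{equation}\label{main}
\alpha^t=\frac{t\theta+(t\rho)^*\beta}{z(t\rho)-tf}
\end{equation}
on open subsets of $Y$, where the function $z$ and the form $\beta$ are universal and given by Weierstrass functions. Our main results, Theorems \ref{forward} and \ref{converse}, state that the curvature of $\alpha^t$ defines a quaternion-K\"ahler metric $g_t$, that completeness passes from $Y$ to $g_t$ when $t>0$, and that the construction is a bijection onto an explicitly described open class of $SU(2)$-invariant metrics. Monopoles are treated in \S\ref{monopoles}.

Several ingredients are due to others. Swann \cite{S91} treated hyper-K\"ahler cones, for which $\rho$ vanishes identically. The failure of a permuting action to be conical was studied in \cite{BGM93,P04}. Imposing $\rho=0$ is related to Bielawski's twistor quotients \cite{B01}, and the device of adjoining a copy of $\mathbb H$ is familiar from the abelian correspondence. The eight-manifold is Dancer's \cite{D93}, and hyper-K\"ahler quotients with it, as in the proof of Theorem \ref{converse}, were introduced in \cite{B97}. Complete inhomogeneous quaternion-K\"ahler metrics have been found by other methods, for example in \cite{G91,L91}. To our knowledge the reduction, the correspondence and the completeness statements are new.

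\section{Calculus of permuting actions}\label{calculus}
Write $G=SU(2)$. We identify its Lie algebra with $\R^3$ so that the bracket is the cross product, and denote the standard basis by $\xi_a$. Repeated indices are summed. Metrics may be indefinite unless they are called Riemannian. In dimension four, quaternion-K\"ahler means ASD and Einstein.

Three $2$-forms are a \emph{K\"ahler triple} for a metric $g$ if $\omega_a=g(I_a\cdot,\cdot)$ for almost complex structures with $I_1I_2=I_3$. The triple determines $g$, and $t\omega_a$ is a triple for $tg$ whenever $t\ne0$. A closed triple is a hyper-K\"ahler structure, by \cite[Lemma 6.8]{H87}.

\begin{defn}[Permuting action]
An action of $G$ on a hyper-K\"ahler manifold is permuting if the $\R^3$-valued form $(\omega_1,\omega_2,\omega_3)$ is equivariant.
\end{defn}

If $K_a$ generates $\exp(-s\xi_a)$, then $[K_a,K_b]=\epsilon_{abc}K_c$ and $\mathcal L_{K_a}\omega_b=\epsilon_{abc}\omega_c$. Define
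\[
\chi_{ab}=\iota_{K_a}\omega_b,\qquad \theta_c=\tfrac12\epsilon_{abc}\chi_{ab},\qquad A_{ab}=g(K_a,K_b),\qquad \omega_d(K_a,K_b)=\epsilon_{abc}M_{cd},
\]
and write $M=f+\rho$, with $f$ scalar and $\rho$ trace-free. All these objects are equivariant. They add under products, and they are multiplied by $t$ when $g$ is.

\begin{lemma}\label{identities}
The matrix $M$ is symmetric, and
\begin{equation}\label{ids}
d\theta_a=\omega_a,\qquad \chi_{ab}=\delta_{ab}\,df-\tfrac12d\rho_{ab}+\epsilon_{abc}\theta_c,\qquad \theta_a(K_b)=-f\delta_{ab}+\tfrac12\rho_{ab}.
\end{equation}
\end{lemma}
\begin{proof}
Cartan's formula gives $d\chi_{ab}=\epsilon_{abc}\omega_c$, and hence the first identity. It also gives
\[
d\big(\omega_d(K_a,K_b)\big)=\mathcal L_{K_b}\chi_{ad}-\iota_{K_b}d\chi_{ad}=\epsilon_{bae}\chi_{ed}+\epsilon_{bde}\chi_{ae}-\epsilon_{ade}\chi_{be},
\]
which says that $dM=\tr\chi-\chi-\chi^T$. The skew part of $M$ is therefore locally constant. Being equivariant, it vanishes. Taking the trace gives $3\,df=\tr\chi$, and the second identity follows. Finally, $\theta_c(K_d)=\frac12\epsilon_{abc}\epsilon_{ade}M_{eb}=\frac12(M_{cd}-3f\delta_{cd})$.
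\end{proof}

Suppose that $G$ acts locally freely on a manifold $P$ of dimension $4n+3$, $n\ge1$. A \emph{connection} is an equivariant $\R^3$-valued $1$-form with $\alpha_a(K_b)=\delta_{ab}$. Its curvature
\[
F_a=d\alpha_a+\tfrac12\epsilon_{abc}\,\alpha_b\wedge\alpha_c
\]
is horizontal. We use the following form of Swann's theorem.

\begin{prop}[\cite{S91}]\label{swann}
Suppose that $F$ is a K\"ahler triple for a metric $g_Q$ on $\ker\alpha$. Then the forms $d(\kappa\alpha_a)$ are a hyper-K\"ahler structure on $C=\{\kappa>0\}\times P$, with metric
\begin{equation}\label{cone}
\kappa g_Q-\kappa^{-1}d\kappa^2-\kappa\,\alpha_a\alpha_a .
\end{equation}
The metric $g_Q$ descends to a quaternion-K\"ahler metric on the orbifold $P/G$, with $\Ric=-(n+2)g_Q$, and $\alpha$ is the Levi-Civita connection on its quaternionic bundle. Every quaternion-K\"ahler metric with this Ricci tensor arises so, with $P$ its $SO(3)$-bundle of K\"ahler triples.
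\end{prop}

To check the constant, put $\kappa=r^2/4$. The negative of (\ref{cone}) is then a cone over a $3$-Sasakian metric whose base metric $-g_Q/4$ has Einstein constant $4(n+2)$. The action on $C$ is permuting, with $\theta=\kappa\alpha$ and $M=-\kappa$.

\section{Quaternion-K\"ahler reduction of a permuting action}\label{reduction}
\begin{thm}[Reduction]\label{red}
Let $Y$ be a hyper-K\"ahler manifold of dimension $4n+8$, $n\ge1$, with a permuting action. Then
\[
P=\{\rho=0,\ f\ne0,\ \det(A-f)\ne0\}
\]
is a submanifold of codimension five, $G$ acts locally freely on it, and $\alpha=-\theta/f$ is a connection. Its curvature is a K\"ahler triple for the metric on $\ker\alpha$ given by
\begin{equation}\label{metric}
g_Q(v,v)=\frac{df(v)^2}{f^2}-\frac1f\Big(g(v,v)-x^T(A-f)^{-1}x\Big),\qquad x_a=g(K_a,v).
\end{equation}
Thus $P/G$ is quaternion-K\"ahler, with $\Ric=-(n+2)g_Q$.

If $g$ is Riemannian, then $P^-=\{\rho=0,\ f<0\}$ lies in $P$, and $g_Q$ is Riemannian on $P^-/G$. It is complete there if $g$ is complete.
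\end{thm}
\begin{proof}
Fix $y\in P$. Give $V=T_yY\oplus\mathbb H$ the metric $\tilde g=g\oplus(-f)|\cdot|^2$, and let $I_a$ act on $\mathbb H$ by left multiplication by the imaginary unit $i_a$. Put $\tilde K_a=(K_a,-i_a)$. Since $\rho(y)=0$,
\begin{equation}\label{orth}
\tilde\omega_d(\tilde K_a,\tilde K_b)=f\epsilon_{abd}-f\epsilon_{abd}=0,\qquad \tilde g(\tilde K_a,\tilde K_b)=(A-f)_{ab}.
\end{equation}
The Gram matrix of the twelve vectors $\tilde K_a$, $I_b\tilde K_a$ therefore consists of four diagonal blocks $A-f$. So these vectors are a basis of a non-degenerate quaternionic subspace $U$, and $U^\perp$ is a non-degenerate quaternionic subspace of real dimension $4n$.

We claim that the eight trace-free components of $\chi$ are independent at $y$. Suppose that $s_{ab}I_bK_a=0$ with $\tr s=0$. Pairing with $K_c$ gives $fs_{ab}\epsilon_{acb}=0$, so $s$ is symmetric. Then $s_{ab}i_bi_a=0$ as well. Hence $s_{ab}I_b\tilde K_a=0$, and $s=0$.

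By (\ref{ids}), $\rho$ is therefore a submersion at $y$, the action is locally free, and $\alpha$ is a connection on $P$. Its horizontal space is
\[
\mathcal H=\{v\in T_yY:\ \chi_{ab}(v)=\delta_{ab}\,df(v)\},
\]
of dimension $4n$. On $\mathcal H$ we have $F_a=-\omega_a/f$.

For $v\in\mathcal H$ let $\hat v=(v,df(v)/f)\in V$. Then $\tilde g(I_b\tilde K_a,\hat v)=\chi_{ab}(v)-\delta_{ab}\,df(v)=0$. The orthogonal projection of $\hat v$ to $U^\perp$ is consequently
\[
\pi v=\hat v-c_a\tilde K_a,\qquad c=(A-f)^{-1}x .
\]
If $\pi v=0$, the imaginary part of the second component gives $c=0$, and so $v=0$. Thus $\pi:\mathcal H\to U^\perp$ is an isomorphism. The vectors $\tilde K_a$ are $\tilde\omega_d$-orthogonal to each other and to every $\hat v$, and the second component of $\hat v$ is real. Hence
\[
\tilde\omega_d(\pi v,\pi w)=\tilde\omega_d(\hat v,\hat w)=\omega_d(v,w).
\]
So $F$ is a K\"ahler triple for $-f^{-1}\pi^*\tilde g$, which is (\ref{metric}), and Proposition \ref{swann} applies.

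Now let $g$ be Riemannian and $f<0$. Then $A-f$ and $\tilde g$ are positive definite, and so is $g_Q$. The first component of $\pi v$ differs from $v$ by a vector tangent to the orbit, and the real part of the second is $df(v)/f$. Writing $v^\perp$ for the part of $v$ normal to the orbit, we obtain
\begin{equation}\label{lower}
g_Q(v,v)\ \ge\ \frac{df(v)^2}{f^2}+\frac{g(v^\perp,v^\perp)}{|f|}.
\end{equation}
Take a curve of finite length in $P^-/G$, and lift it to $P^-$ orthogonally to the orbits. By (\ref{lower}), $\log|f|$ is bounded along the lift, and so the lift has finite $g$-length. If $g$ is complete it has a limit, and the limit lies in $P^-$.
\end{proof}

\section{Nahm's equations and an auxiliary eight-manifold}\label{nahm}
Consider $\mathfrak{su}(k)$-valued solutions on $0<s<1$ of
\begin{equation}\label{nahmeq}
\dot T_1+[T_0,T_1]+[T_2,T_3]=0\quad\text{and its cyclic permutations}.
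\end{equation}
At each end we require either regularity, or a simple pole of $(T_1,T_2,T_3)$ whose residues are a fixed irreducible representation of $\mathfrak{su}(2)$. The quotient by gauge transformations trivial at both ends is a Riemannian hyper-K\"ahler manifold \cite{K88,N93,D93,B97}. With $\langle X,X'\rangle=-2\tr XX'$, its K\"ahler forms are
\[
\omega_1=\int_0^1\big(\langle dT_0\wedge dT_1\rangle+\langle dT_2\wedge dT_3\rangle\big)\,ds
\]
and its cyclic permutations. There is a permuting action: one rotates $(T_1,T_2,T_3)$, and then restores the residues by a gauge transformation which is trivial at any regular end.

\begin{lemma}\label{fp}
On these spaces $M_{ab}$ is the Hadamard finite part of $\int_0^1\langle T_a,T_b\rangle\,ds$.
\end{lemma}
\begin{proof}
Let $D\eta=([\eta,T_0]-\dot\eta,[\eta,T_1],[\eta,T_2],[\eta,T_3])$. If $v$ solves the linearisation of (\ref{nahmeq}), then
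\begin{equation}\label{total}
\text{the integrand of }\omega_d(D\eta,v)\text{ is }-\tfrac{d}{ds}\langle\eta,v_d\rangle .
\end{equation}
The field $K_a$ is represented by $r_a+D\eta_a$, where $(r_a)_0=0$ and $(r_a)_b=\epsilon_{abc}T_c$. The integrand of $\omega_d(r_a,r_b)$ is $\epsilon_{abc}\langle T_c,T_d\rangle$.

Choose $T_0=0$ and $\eta_a$ constant near the ends, and integrate over $[\delta,1-\delta]$. By (\ref{total}), the remaining terms are boundary terms, linear in $T$ with constant coefficients. They vanish at a regular end, where $\eta_a=0$. At a pole $T_a=\sigma_a/s+O(s)$; there is no constant term because $\mathfrak{su}(k)$ has no trivial summand under the residues. So the boundary terms have zero finite part.
\end{proof}

Let $N$ be the space obtained for $k=2$, with residues $\xi_a$ at $s=0$ and regularity at $s=1$. We describe it explicitly. For a trace-free symmetric matrix $e\in\Sym$, let $\wp(s;e)$ be the Weierstrass function with $\dot\wp^2=4\det(\wp-e)$, and let $\zeta(s;e)$ be the odd function with $\dot\zeta=-\wp$. Let $\varpi(e)\in(0,\infty]$ be the first positive pole of $\wp$. Put
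\[
S(s;e)=\big(\wp(s;e)-e\big)^{1/2},\qquad \Delta=\{e:\varpi(e)>1\},\qquad z(e)=\zeta(1;e),
\]
where $S$ is the branch which is analytic in $s\in(0,\varpi)$ and asymptotic to $1/s$.

When $T_0=0$, regard $T_1,T_2,T_3$ as the columns of a $3\times3$ matrix $T$. Then (\ref{nahmeq}) reads $\dot T=-\operatorname{cof}T$. Rotations on the left and right diagonalise $T$, and the flow preserves diagonal matrices, on which it is the Euler top. It follows that the solutions which blow up at $s=0$ are exactly $T=RS(s;e)$, with $R\in SO(3)$.

Given a point of $N$, remove $T_0$ by the gauge transformation which is trivial at $s=1$, and let $R\in G$ be its value at $s=0$. This identifies
\[
N=G\times\Delta,\qquad T=RS(s;e).
\]
The permuting action is $(R,e)\mapsto(R\gamma^{-1},\gamma e\gamma^{-1})$, and it is free. Since $T^TT=\wp-e$, Lemma \ref{fp} gives
\begin{equation}\label{MN}
f^N=-z(e),\qquad \rho^N=-e .
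\end{equation}

Gauge transformations at $s=1$ give a second action, $(R,e)\mapsto(\gamma R,e)$, which commutes with the first and preserves each $\omega_a$. In each complex structure $N\cong SL(2,\mathbb C)\times\mathbb C$, and this action is by translation \cite{B97}. Let $X_\xi$ generate $\exp(s\xi)$ for it. By (\ref{total}), $d(\theta^N_a(X_\xi))=-\iota_{X_\xi}\omega_a=d\langle\xi,T_a(1)\rangle$. Equivariance fixes the constant of integration, so
\begin{equation}\label{moment}
\theta^N_a(X_\xi)=\langle\xi,T_a(1)\rangle .
\end{equation}

Define $\beta$ to be the restriction of $\theta^N$ to $\{1\}\times\Delta$. It is a smooth $\R^3$-valued $1$-form on $\Delta$, equivariant under conjugation. It vanishes at $e=0$, because there is no non-zero equivariant linear map $\Sym\to\R^3$. At a diagonal $e$ with distinct entries, (\ref{ids}), (\ref{MN}) and (\ref{moment}) give
\[
\beta_1=\Big(z(e)-\tfrac12e_1-S_{11}(1;e)\Big)\frac{de_{23}}{e_3-e_2}\quad\text{and its cyclic permutations}.
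\]
Here the coefficient is found by evaluating on $K_1-X_{\xi_1}$, and the other components vanish by equivariance under diagonal rotations.

The next two lemmas are proved in Appendix \ref{appA}.

\begin{lemma}\label{zeta}
The set $\Delta$ is open and star-shaped about $0$. On it $z$ is smooth, $z\le z(0)=1$, and $z\to-\infty$ at every point of $\partial\Delta$. Moreover $\frac{d}{dt}\big(z(te)/t\big)<0$ when $t>0$ and $te\in\Delta$.
\end{lemma}

Any real $3\times3$ matrix can be written $O\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3)O'$ with $O,O'\in SO(3)$ and $\lambda_1\ge\lambda_2\ge|\lambda_3|$. Call it \emph{regular} if $\lambda_2+\lambda_3>0$. In particular, a matrix with distinct singular values is regular.

\begin{lemma}\label{regular}
The map $(\tau,R,e)\mapsto\tau^{-1}RS(1;e)$ is a diffeomorphism from $\R_+\times SO(3)\times\Delta$ onto the set of regular matrices.
\end{lemma}

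\section{The correspondence}\label{correspondence}
Let $(Y,g)$ be a Riemannian hyper-K\"ahler manifold of dimension $4n\ge4$ with a permuting action, and let $t\ne0$. Put $\varphi_t=z(t\rho)-tf$. Where $t\rho\in\Delta$ and $\varphi_t>0$, define $\alpha^t$ by (\ref{main}), and set
\[
\Omega^t_a=t^{-1}\big(d\alpha^t_a+\tfrac12\epsilon_{abc}\,\alpha^t_b\wedge\alpha^t_c\big).
\]
Let $Y_t$ be the largest open set on which $\Omega^t$ is defined and is the K\"ahler triple of a Riemannian metric. Call this metric $g_t$.

\begin{thm}[From hyper-K\"ahler to quaternion-K\"ahler]\label{forward}\leavevmode
\begin{enumerate}
\item The metric $g_t$ is quaternion-K\"ahler, with $\Ric=-(n+2)t\,g_t$. It is invariant under $G$, and under every symmetry of the triple $\omega$ which commutes with $G$.
\item Every compact subset of $Y$ lies in $Y_t$ for small $|t|$, and $g_t\to g$ smoothly on it as $t\to0$.
\item If $t>0$, then $Y_t=\{t\rho\in\Delta,\ \varphi_t>0\}$. If in addition $g$ is complete, so is $g_t$.
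\item Let $t>0$, and suppose that $f$ is proper and bounded below. Then $g_t$ is complete, and there is an equivariant diffeomorphism $Y\to Y_t$. It may be taken to be the identity on any given compact set once $t$ is small.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Y'=(Y,tg)\times N$, with the diagonal permuting action, and mark its invariants with a prime. By (\ref{MN}),
\[
\rho'=t\rho-e,\qquad f'=tf-z(e).
\]
So $\{\rho'=0\}$ is a principal $G$-bundle over $\{t\rho\in\Delta\}\subset Y$, with the section $y\mapsto(y,1,t\rho(y))$. Along this section $f'=-\varphi_t$, and the connection $-\theta'/f'$ pulls back to $\alpha^t$.

(1) Apply Proposition \ref{swann} over $Y_t$, with $g_Q=tg_t$. The triple $\Omega^t$ is built equivariantly from $\omega$ and the action, which gives the invariance.

(2) Work on a relatively compact open set. As $t\to0$ we have $\varphi_t\to1$, and $A'-f'$ tends to the positive definite matrix $A^N|_{e=0}+1$. By Theorem \ref{red}, $\Omega^t$ is a K\"ahler triple for small $|t|$. Since $\beta$ vanishes at $0$, we have $(t\rho)^*\beta=O(t^2)$, and so $\alpha^t=t\theta+O(t^2)$ with all derivatives. Hence $\Omega^t\to\omega$. The associated metrics converge to $g$, and in particular are Riemannian.

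(3) For $t>0$ the manifold $Y'$ is Riemannian, and Theorem \ref{red} gives the description of $Y_t$. Take a curve of finite $g_t$-length. As in the proof of that theorem, it has a lift of finite length in $Y'$ along which $\varphi_t$ is bounded away from zero. The $Y$-component of the lift converges, since $g$ is complete. Then $e=t\rho$ converges as well. As $z(e)>tf$ stays bounded below, Lemma \ref{zeta} puts the limit of $e$ in $\Delta$. So the curve stays in a compact subset of $Y_t$.

(4) Since $z\le1$, the set $Y_t$ lies in the compact set $\{f\le1/t\}$. The argument of (3) therefore gives completeness.

Fix $y$. By Lemma \ref{zeta}, the function $t\mapsto\varphi_t(y)/t$ is defined on an interval $(0,t_{\max})$ and has negative derivative. It tends to $+\infty$ at $0$, and to $-\infty$ at $t_{\max}$ if this is finite. Let $r(y)$ be the reciprocal of its zero, with $r(y)=0$ if there is none. Then
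\[
Y_t=\{r<1/t\}.
\]
These sets are open, and the implicit function theorem applies where $r>0$. So $r$ is invariant, continuous, and smooth where positive. From $z\le1$ we get $r\ge f$, so $r$ is proper.

Suppose that $r(y)=1/t>0$. At the corresponding point of $Y'$ we have $M'=0$, and $A'>0$ because the action is free. The nine vectors $I_bK'_a$ have a Gram matrix consisting of three blocks $A'$, so they are independent. By (\ref{ids}), $df'$ is non-zero on $\ker d\rho'$. Since $f'$ is invariant, $d\varphi_t(y)\ne0$, and hence $dr(y)\ne0$.

The flow of $\nabla r/|\nabla r|^2$ now identifies $\{r>0\}$ equivariantly with $(0,\infty)\times r^{-1}(1)$. A diffeomorphism $(0,\infty)\to(0,1/t)$ which is the identity below $1/(2t)$ gives the required map.
\end{proof}

If $g$ is not flat, then $g_t$ is not locally symmetric for small $|t|$. Indeed, there are finitely many symmetric models in each dimension, so the curvature would otherwise be $O(|t|)$.

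We turn to the converse. Let $(Q,\hat g)$ be a Riemannian quaternion-K\"ahler manifold with $\Ric=-(n+2)t\hat g$, $t\ne0$. Suppose that $G$ acts on it, preserving the metric and the quaternionic structure. Let $(P,\alpha)$ be given by Proposition \ref{swann} for $g_Q=t\hat g$. The action lifts to $P$, and we again write $X_\xi$ for its generators. The \emph{moment map} is the matrix $\mu$ whose columns satisfy
\[
\langle\xi,\mu_a\rangle=\alpha_a(X_\xi).
\]
Where $\mu$ is regular, Lemma \ref{regular} gives unique smooth $\tau>0$ and $T\in N/{\pm1}$ with $\tau\mu=T(1)$.

\begin{defn}[Admissibility]
The action is admissible at a point if $\mu$ is regular there and the quadratic form
\[
B(\xi)=\tau\Big(t\,|X_\xi|^2_{\hat g}-\sum_a\langle\xi,\mu_a\rangle^2\Big)-|X_\xi(T)|_N^2
\]
is negative definite.
\end{defn}

This is an open condition. For positive scalar curvature, that is $t<0$, the condition on $B$ holds automatically.

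\begin{thm}[From quaternion-K\"ahler to hyper-K\"ahler]\label{converse}
Fix $t\ne0$ and a $G$-manifold $Y$ of dimension $4n$. The assignment $\omega\mapsto\Omega^t$ induces a bijection between
\begin{enumerate}
\item[(a)] Riemannian hyper-K\"ahler structures for which the action is permuting and $Y_t=Y$, and
\item[(b)] invariant Riemannian quaternion-K\"ahler structures with $\Ric=-(n+2)t\hat g$ for which the action is everywhere admissible.
\end{enumerate}
In particular, any $SU(2)$-invariant quaternion-K\"ahler metric of positive scalar curvature is given by \textup{(\ref{main})} wherever its moment map is regular.
\end{thm}
\begin{proof}
Start from (b). Let $C$ be the cone (\ref{cone}), and let $\bar N$ be $N$ with its metric negated. On $C\times\bar N$ we have $\theta=\kappa\alpha-\theta^N$. The fields $X_\xi$ generate a free action preserving the K\"ahler forms. By (\ref{moment}), its hyper-K\"ahler moment map is $\kappa\mu-T(1)$. Let $L$ be the zero set. By Lemma \ref{regular}, $\kappa=\tau$ on $L$, and $L$ is a double cover of $P$. The metric induced on the orbits in $L$ is $B$.

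As $B$ is non-degenerate, the hyper-K\"ahler quotient \cite{HKLR} exists. Its tangent space is the orthogonal complement of the quaternionic span of the orbit, and that span is negative definite of dimension twelve. If $t>0$, then $C\times\bar N$ has signature $(4n,12)$. If $t<0$, it is negative definite. In both cases the quotient metric is $tg$ with $g$ Riemannian.

We identify the quotient with the slice $\{R=1\}\subset L$. Each fibre of $P$ is mapped bijectively to $SO(3)$ by $R$, so this slice is a section of $P\to Y$. The permuting action descends to the quotient. On the slice it must be followed by the second action of the same group element, in order to restore $R=1$. It therefore becomes the given action on $Y$.

The invariants $\theta$ and $M$ of the quotient pull back to those of $C\times\bar N$. Along the slice this says
\[
t\theta=\tau\alpha-e^*\beta,\qquad tM=-\tau+z(e)+e .
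\]
Hence $t\rho=e$, $\varphi_t=\tau>0$ and $\alpha^t=\alpha$. So $Y_t=Y$, and $\Omega^t$ defines the given quaternion-K\"ahler structure.

Now start from (a), and use the notation of the proof of Theorem \ref{forward}. The bundle $\{\rho'=0\}\subset Y'$ double covers the bundle of K\"ahler triples of $tg_t$. The action on $Y$ lifts to the second action on the factor $N$. By (\ref{moment}), $\mu=T(1)/\varphi_t$. So $\mu$ is regular, $\tau=\varphi_t$, and $L$ is identified with $\{\rho'=0\}$. On it $\kappa\alpha-\theta^N$ is the pullback of $t\theta$. The K\"ahler forms of $C\times\bar N$ therefore restrict to the pullbacks of $t\omega_a$, and the quotient construction returns $\omega$.

It remains to check that $B$ is negative definite. Let $\xi$ lie in its radical. The orbits in $L$ are isotropic for each K\"ahler form, so $I_1X_\xi$ is tangent to $L$. It annihilates the second K\"ahler form on $L$, because $X_\xi$ annihilates the third. As $\omega_2$ is non-degenerate on $Y$, we have $I_1X_\xi=X_{\xi'}$ for some $\xi'$. But $SL(2,\mathbb C)$ acts freely on $N$, so $\xi=0$. Thus $B$ is non-degenerate, and since $g$ is Riemannian, the signature count above forces $B<0$.
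\end{proof}

\begin{exmp}[Cotangent bundles]
With both ends regular, (\ref{nahmeq}) gives Kronheimer's metric on $T^*SL(k,\mathbb C)$ \cite{K88}. Here $3f=\int_0^1|T|^2ds$, where $|T|^2=\sum_{a=1}^3|T_a|^2$. In the gauge $T_0=0$ we have $|\dot T|\le c|T|^2$, so by Gr\"onwall's inequality a bound on $f$ bounds $T$ on $[0,1]$. Thus $f$ is proper. By Theorem \ref{forward}, $T^*SL(k,\mathbb C)$ carries complete quaternion-K\"ahler metrics invariant under $SU(k)\times SU(k)\times SO(3)$.
\end{exmp}

\section{Monopoles and Hitchin's metrics}\label{monopoles}
Let $\mathcal M_k$ be the moduli space of centred Euclidean $SU(2)$ monopoles of charge $k\ge2$. It has dimension $4k-4$, and rotations act on it by a permuting action \cite{AH88}. It is the set of $\mathfrak{su}(k)$-valued solutions of (\ref{nahmeq}) with $T_0=0$ and irreducible poles at both ends, modulo conjugation. The corresponding space of \S\ref{nahm} is its $k$-fold cover, and the metric there is the $L^2$ metric \cite{N93}, whose scale we fix accordingly. The following is proved in Appendix \ref{appB}.

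\begin{lemma}\label{proper}
The function $f$ is proper and bounded below on $\mathcal M_k$.
\end{lemma}

Combining this with Theorem \ref{forward} gives:

\begin{thm}\label{allcharges}
For every $k\ge2$ and $t>0$, the manifold $\mathcal M_k$ carries a complete $SO(3)$-invariant quaternion-K\"ahler metric with Einstein constant $-(k+1)t$. For small $t<0$ there are invariant quaternion-K\"ahler metrics with this Einstein constant, now positive, on open subsets which exhaust $\mathcal M_k$ as $t\to0$. From both sides the metrics converge to the $L^2$ metric, smoothly on compact sets.
\end{thm}

To compare with Hitchin's metrics, we write the construction out in four dimensions. Consider an $SO(3)$-invariant ASD Einstein metric with principal isotropy $\mathbb Z_2\times\mathbb Z_2$. Along a geodesic normal to the orbits, the isotropy makes the moment map diagonal, say $\mu=\operatorname{diag}(m_1,m_2,m_3)$. In an invariant frame $\alpha_1=m_1\sigma_1$ and so on, where $d\sigma_1=-\sigma_2\wedge\sigma_3$. Put $p_1=m_2m_3-m_1$, and define $p_2,p_3$ cyclically. Then $F_1=dm_1\wedge\sigma_1+p_1\,\sigma_2\wedge\sigma_3$. So each $p_a$ is non-zero on principal orbits, and
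\begin{equation}\label{bianchi}
t\hat g=\frac{dm_1\,dm_2}{p_3}+\frac{p_2p_3}{p_1}\sigma_1^2+\frac{p_3p_1}{p_2}\sigma_2^2+\frac{p_1p_2}{p_3}\sigma_3^2 .
\end{equation}

\begin{exmp}[Charge two]
We have $\mathcal M_2=\{e:\varpi(e)=1\}\cong S^4\setminus\RP^2$. The eigenvalues of $e$ are distinct except on one orbit $\RP^2$, the \emph{bolt}. Lemma \ref{fp} gives $\rho=-e$ and $f=-2\zeta(\frac12;e)$. Put $t=-u^2$ with $u>0$. Since $\mu=T(1)/\varphi_t$, the homogeneity of the Weierstrass functions gives
\begin{equation}\label{m}
m_a=\frac{\big(\wp(u;e)-e_a\big)^{1/2}}{\zeta(u;e)-2u\,\zeta(\frac12;e)} .
\end{equation}
On the bolt the denominator is $\pi\cot\pi u$. The conditions $t\rho\in\Delta$ and $\varphi_t>0$ hold there exactly when $u<\frac12$.

For such $u$, write (\ref{m}) in terms of Jacobi functions of argument $2\mathbf Ku$. The numerators are $2\mathbf K(\operatorname{cs},\operatorname{ds},\operatorname{ns})$ and the denominator is $2\mathbf K(\mathrm Z+\operatorname{cn}\operatorname{ds})$, where $\mathrm Z$ is Jacobi's zeta function. At infinity in $\mathcal M_2$ the modulus tends to $1$, and $\mathrm Z\to1-2u$. Hence
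\begin{equation}\label{limit}
(m_1,m_2,m_3)\longrightarrow\Big(0,\ 0,\ \frac1{1-2u}\Big).
\end{equation}
\end{exmp}

For each integer $\ell\ge3$, Hitchin \cite{H96} constructed an $SO(3)$-invariant ASD Einstein orbifold metric of positive scalar curvature on $S^4\subset\Sym$. It is smooth away from one of the two singular orbits $\RP^2$, along which it has cone angle $2\pi/(\ell-2)$. On the other singular orbit, the isotropy circle rotates the self-dual $2$-forms with weight one \cite{GWZ08}. These are the only properties we use.

\begin{thm}\label{hitchin}
For $t=-1/\ell^2$ the metric $g_t$ is defined on all of $\mathcal M_2$, and it is homothetic to Hitchin's metric with cone angle $2\pi/(\ell-2)$.
\end{thm}
\begin{proof}
Write Hitchin's metric in the form (\ref{bianchi}). Let $s$ be the distance from the smooth singular orbit, at which $\sigma_1$ collapses. By (\ref{bianchi}), $p_2$ and $p_3$ vanish to exactly first order at $s=0$, while $p_1(0)\neq0$ and $dm_1/ds=O(s)$. The weight condition says that $|m_1(0)|=1$. After changing signs in pairs, $m(0)=(1,c,c)$ with $c\ge0$.

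Now $p_2+p_3=(m_1-1)(m_2+m_3)=O(s^2)$, so $p_2p_3<0$ for small $s>0$. Positive scalar curvature makes (\ref{bianchi}) negative definite. Hence $p_1(0)=c^2-1>0$, and $\mu$ is regular on this orbit.

Let $U$ be the largest tube about the orbit, disjoint from the other singular orbit, on which $\mu$ is regular. By Theorem \ref{converse}, the metric on $U$ comes from a hyper-K\"ahler metric with a permuting action and a smooth bolt. The invariant hyper-K\"ahler equations have only one such solution up to scale, namely the Atiyah--Hitchin metric \cite[Chapter 9]{AH88}. So $U$ is identified with a tube about the bolt in $\mathcal M_2$, and (\ref{m}) holds on it for some $u\in(0,\frac12)$.

At the outer end of $U$ in $S^4$, the matrix $\mu$ has a finite limit. This limit has a repeated singular value, since it is either irregular or invariant under a circle. If the tube in $\mathcal M_2$ were bounded, (\ref{m}) would give distinct singular values. So $U=\mathcal M_2$, and the limit is (\ref{limit}). There $p_1=0$, which cannot happen on a principal orbit. Thus $U$ extends to the conical orbit.

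On that orbit the isotropy circle rotates the tangent plane at rate $1$ and the normal cone at rate $2/(\ell-2)$. The simple singular value of $\mu$ is the rate at which it rotates the self-dual forms. Therefore
\[
\frac1{1-2u}=\Big|1\pm\frac2{\ell-2}\Big| .
\]
The left-hand side exceeds $1$, so the sign is $+$ and $u=1/\ell$.
\end{proof}

\section{Conclusion}
Hitchin's Einstein metrics are the charge two case of a construction which applies to every hyper-K\"ahler manifold with a permuting action. Up to scale, all of them correspond to the same hyper-K\"ahler metric.

Two matters are not settled here. For $k\ge3$ and $t<0$ we have not determined the maximal domain of $g_t$ or its metric completion. Also, $g_t$ is defined in terms of Euclidean monopoles, and for $k\ge3$ we make no claim that it describes hyperbolic ones. Its complexification is a torsion-free Grassmannian structure with a compatible metric. The obstructions of \cite{M26} could be used to compare it with the structures that come from hyperbolic monopoles \cite{BS13,FH24}.

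\appendix
\section{Properties of the Euler top}\label{appA}
Order the eigenvalues of $e$ as $e_1\ge e_2\ge e_3$.

\begin{proof}[Proof of Lemma \ref{zeta}]
We have $\varpi(e)=\int_{e_1}^\infty\det(x-e)^{-1/2}dx$. This is continuous as a map into $(0,\infty]$, and homogeneous of degree $-\frac12$. So $\Delta$ is open and star-shaped, and $\varpi=1$ on $\partial\Delta$. The functions $\wp$, $\zeta$ and $S$ are analytic in $(s,e)$ for $0<s<\varpi(e)$. This follows from the Laurent expansions for small $s$, and then from the differential equations.

On this interval $\wp\ge e_1$. Since $\tr e=0$, the inequality of arithmetic and geometric means gives $\dot\wp^2\le4\wp^3$, and hence $\wp\ge s^{-2}$. Therefore
\[
z(e)=1-\int_0^1\big(\wp(s;e)-s^{-2}\big)\,ds\le1 ,
\]
with equality at $e=0$. The integral diverges on $\partial\Delta$, so $z\to-\infty$ there by Fatou's lemma.

With $s=\sqrt t$ we have $z(te)/t=\zeta(s;e)/s$, whose $s$-derivative is $-(s\wp+\zeta)/s^2$. The function $s\wp+\zeta$ has derivative $s\dot\wp$. If $\varpi<\infty$, its minimum is at $s=\varpi/2$, where it equals $\sqrt{e_1-e_3}\,\mathbf E>0$ by \cite[\S18.9]{AS64}. Here $\mathbf E$ is the complete elliptic integral of the second kind. If $\varpi=\infty$, the function is non-negative by continuity in $e$, and it is strictly decreasing. So it is again positive.
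\end{proof}

\begin{proof}[Proof of Lemma \ref{regular}]
If $T(s)$ solves $\dot T=-\operatorname{cof}T$, so does $\tau^{-1}T(s/\tau)$. Thus the map is a bijection onto the set of matrices whose backward flow blows up, and $\tau$ is the time this takes.

The backward flow is $\lambda_1'=\lambda_2\lambda_3$ and its cyclic permutations. It preserves the inequalities $\lambda_1\ge\lambda_2\ge|\lambda_3|$, and
\[
(\lambda_2+\lambda_3)'=\lambda_1(\lambda_2+\lambda_3)\ge\tfrac12(\lambda_2+\lambda_3)^2 .
\]
So regular matrices blow up. If $\lambda_2+\lambda_3=0$, then $\lambda_1'\le0$ and the solution stays bounded.

For smoothness of the inverse, flow for a fixed time to a point $T=RS(s;e)$ near the pole. There $e$ and $\wp$ are recovered smoothly from $T^TT=\wp-e$. Then $s=\frac12\int_\wp^\infty\det(x-e)^{-1/2}dx$ and $R=TS^{-1}$.
\end{proof}

\section{Properness for monopoles}\label{appB}
\begin{proof}[Proof of Lemma \ref{proper}]
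Take $T_0=0$, and put $\nu=|T|^2$ and $W(T)=\langle T_1,[T_2,T_3]\rangle$. Nahm's equations say that $\dot T=-\nabla W$. So $\dot\nu=-6W$ and $\ddot\nu=6|\dot T|^2$, and the Cauchy--Schwarz inequality gives $\dot\nu^2\le\frac23\nu\ddot\nu$. Thus $\nu^{-1/2}$ is concave.

Let $c$ be the squared norm of an irreducible triple of residues. By concavity, $s^2\nu$ is non-decreasing, and it tends to $c$ at $s=0$. The analogous statement holds at $s=1$. Lemma \ref{fp} gives
\[
3f+4c=\int_0^{1/2}\Big(\nu-\frac c{s^2}\Big)ds+\int_{1/2}^1\Big(\nu-\frac c{(1-s)^2}\Big)ds .
\]
Both integrands are non-negative, so $f$ is bounded below.

Now consider solutions for which $f$ is bounded above. All estimates below are uniform over this set. The monotonicity of $s^2\nu$ and the bound on the first integral give $s^2\nu=c+O(s)$ for $s\le\frac14$. The same holds at the other end. Since $\nu$ is convex, $T$ is bounded on compact subintervals.

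Put $x=\log s$ and $V=sT$. Then $dV/dx=\nabla\Psi(V)$, where $\Psi(V)=\frac12|V|^2-W(V)$. Along the solution
\[
6\Psi=\frac{d}{ds}\big(s^3\nu\big).
\]
So $\Psi$ increases from $c/6$, and $\int_0^s(6\Psi-c)\,ds=O(s^2)$. By monotonicity, $\Psi-c/6=O(s)$ for $s\le\frac18$. This says that $\int_{-\infty}^x|dV/dx|^2dx=O(e^x)$. Applying the Cauchy--Schwarz inequality on unit intervals and summing gives
\[
|sT(s)-\sigma|=O(s^{1/2}),
\]
where $\sigma$ is the residue at $0$. A similar estimate holds at $1$.

Any sequence of such solutions therefore has a subsequence along which the residues converge, and the solutions converge locally uniformly to a solution with irreducible poles at both ends. The irreducible triples form a non-degenerate critical orbit of $\Psi$ \cite{K90}. By the last estimate, all the trajectories lie in its local unstable manifold for $s$ below a fixed value. Trajectories there depend smoothly on their position at that value, so the convergence holds up to the poles, and hence in $\mathcal M_k$.
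\end{proof}

\end{document}
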